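\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Multivariate Convex Regression at the Minimax Rate in Linear Time}
\author{Claude}
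\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an estimator of a convex Lipschitz function on the unit ball of $\R^d$ whose squared risk is $O_d(n^{-4/(d+4)})$ and whose runtime is $O_d(n)$. The covariate distribution is arbitrary and unknown, and the noise only needs a bounded conditional variance. For $d\ge5$, the best previous efficient estimator, due to Kur and Putterman, loses a factor of up to $(\log n)^{3d}$, takes time $n^{O(d)}$, and needs a known covariate density bounded above and below. For every $\gamma>0$, a variant of our estimator runs in time $O_\gamma(dn^{1+\gamma})$ and attains the minimax rate with a constant independent of the dimension. A convex output with the same risk is available in time polynomial in both $n$ and $d$. We also obtain the minimax rate in linear time for bounded convex regression on a polytope. The method repeatedly tightens a convex upper bound on the regression function, using local averages over cells determined by the approximate subdifferentials of the current bound.
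\end{abstract}

\section{Introduction and Main Results}

We observe $n$ independent copies $(X_i,Y_i)$ of a pair $(X,Y)$ with
\[
Y=f^*(X)+\xi,\qquad X\sim\PP,\qquad \E[\xi\mid X]=0,\qquad \E[\xi^2\mid X]\le\sigma^2 .
\]
The function $f^*$ belongs to a known class $\cF$, while $\PP$ and the law of the noise are unknown. The risk of an estimator $\widehat f$ is
\[
\cR_n(\widehat f,\cF,\PP)=\sup_{f^*\in\cF}\E\int(\widehat f-f^*)^2\,d\PP .
\]
Let $B_d$ be the Euclidean unit ball. We treat two classes.
\begin{enumerate}
\item $\cF_L$, the convex $L$-Lipschitz functions on $\R^d$, with $\PP$ any probability measure on $B_d$. A convex $L$-Lipschitz function $f$ on a convex set $\Omega\subset B_d$ has the extension $x\mapsto\inf_{z\in\Omega}(f(z)+L|x-z|)$ in $\cF_L$, so this covers every convex domain.
\item $\cF^\Gamma(P)$, the convex functions from a $d$-dimensional polytope $P$ to $[-\Gamma,\Gamma]$.
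\end{enumerate}

For a uniform design and Gaussian noise, both classes have minimax risk of order $n^{-4/(d+4)}$ \cite{Bro,YB,GW,HW}. The least squares estimator is a convex program \cite{SS}, but for $d\ge5$ its risk is of order $n^{-2/d}$ up to logarithms \cite{KGGS}. Estimators based on nets, or on least squares over maxima of few affine functions \cite{BGS}, are optimal or nearly so, but are not known to be computable in polynomial time. Tractable alternatives come with weaker guarantees: consistency for the adaptive partitioning method of \cite{HD}, the Lipschitz rate $n^{-2/(d+2)}$ in \cite{Bal}, and the least squares rate in \cite{SB}, the last two up to logarithms.

The closest work, and to our knowledge the best result so far, is that of Kur and Putterman \cite{KP}. For $d\ge5$ and a known $\PP$ whose density is bounded above and below, they obtain risk
\[
O_d\big((L+\sigma)^2\,n^{-4/(d+4)}(\log n)^{3d}\big)\quad\text{in time}\quad n^{O(d)},
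\]
with an analogous result for $\cF^\Gamma(P)$. They conjecture that the logarithms can be removed from the risk of their estimator, and they point out that its runtime is far above that of least squares. With a different estimator, we remove the logarithms, make the runtime linear, and drop the assumptions on $\PP$.

To state the results, put
\[
\nu=\frac{nL^2}{\max(L,\sigma)^2},\qquad
\Psi_n=L^2\big(\nu^{-\frac4{d+4}}+\nu^{-1}\big)\ \le\ 2(L+\sigma)^2n^{-\frac4{d+4}} .
\]
Runtime is measured in the real RAM model. We use the floor function to index tables of size $O_d(n)$.

\begin{theorem}\label{thm:main}
Let $d,n\ge1$. There are estimators, given only the sample, $L$ and $\sigma$, with the following properties for every probability measure $\PP$ on $B_d$.
\begin{enumerate}
\item[(i)] \emph{Linear time.} An estimator with $\cR_n(\widehat f,\cF_L,\PP)\le C(d)\Psi_n$ is computed in time $O_d(n)$, and is then evaluated at any point in time $O_d(1)$.
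\item[(ii)] \emph{Dimension-free constants.} For every $\gamma>0$, an estimator with $\cR_n(\widehat f,\cF_L,\PP)\le C(\gamma)\Psi_n$ is computed in expected time $C(\gamma)dn^{1+\gamma}$, and is evaluated in expected time $C(\gamma)dn^{\gamma}$. The constant $C(\gamma)$ does not depend on $d$.
\item[(iii)] \emph{Convex output.} An estimator with values in $\cF_L$ and $\cR_n(\widehat f,\cF_L,\PP)\le C\Psi_n$ is computed in expected time $C(dn)^C$, where $C$ is an absolute constant.
\end{enumerate}
\end{theorem}

For each fixed $d$, the order in $n$ is optimal already for the uniform design. In the worst case over designs, (ii) and (iii) are optimal up to constants that depend on none of $d,n,L,\sigma$, provided $\sigma\ge L$.

\begin{proposition}\label{prop:lower}
Let $\sigma\ge L$ and let $\xi\sim N(0,\sigma^2)$ be independent of $X$. For all $d,n\ge1$ there is a measure $\PP$ on $B_d$ such that every estimator has $\cR_n(\widehat f,\cF_L,\PP)\ge c\Psi_n$, where $c>0$ is an absolute constant.
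\end{proposition}

Since Theorem \ref{thm:main} holds for every design, it can be applied separately on the pieces of a partition. This gives the bounded case.

\begin{theorem}\label{thm:poly}
Let $P\subset\R^d$ be a polytope with nonempty interior. There is an estimator, given only the sample, $P$, $\Gamma$ and $\sigma$, that runs in time $O_P(n)$ and satisfies
\[
\cR_n(\widehat f,\cF^\Gamma(P),\PP)\le C(P)\,\theta\,(\Gamma+\sigma)^2n^{-\frac4{d+4}}
\]
whenever $\PP$ has density at most $\theta$ with respect to the uniform probability measure on $P$.
\end{theorem}

A convex Lipschitz function is within $t$ of an affine function on each of about $t^{-d/2}$ cells. The difficulty is that the shapes of these cells depend on the function. Kur and Putterman examine all simplices spanned by $n$ random points, which is the source of their runtime. We instead maintain a convex function $U\ge f^*$ with $U-f^*\le t$ on most of the mass. At every point where this bound holds, the subgradients of $f^*$ lie in the $t$-subdifferential of $U$. Hence suitable cells can be computed from $U$, and one average in each cell halves $t$.

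Certifying all the averages simultaneously costs a factor $\log n$ per cell. This is affordable at coarse scales, where cells are few. At the last few scales, the remaining uncertainty inside a cell is so small that we can list all possible outcomes and select one. No logarithm is then lost.

Several ingredients come from earlier work. Our cells are versions of Macbeath regions \cite{Mac}, whose stability and covering properties go back to \cite{ELR,BL}. Hierarchies of such regions are used in computational geometry to approximate a \emph{given} convex body \cite{AFM17,AM}. Counting them through volume products is an idea of Arya, da Fonseca and Mount \cite{AFM23}, and related volumes in the product of a space and its dual appear in Funk geometry \cite{FVW}. We prove the version we need. The final selection uses the minimax median-of-means rule of Lecu\'e and Lerasle \cite{LL}; see also \cite{LM}. The conversion to a convex output by projection follows \cite{KP}.

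Section \ref{sec:est} constructs the estimator, bounds its risk, and proves Theorem \ref{thm:main}(ii), using lemmas proved in Appendix \ref{app:lemmas}. Parts (i) and (iii) are completed in Appendices \ref{app:linear} and \ref{app:proper}. Theorem \ref{thm:poly} and Proposition \ref{prop:lower} are proved in Appendices \ref{app:poly} and \ref{app:lower}.

\begin{remark}
The results have the following limits.
\begin{enumerate}
\item The estimators in (i), (ii) and Theorem \ref{thm:poly} are piecewise affine and need not be convex. We do not know how to obtain a convex output at the exact rate in linear time.
\item For $\sigma<L$ the bound is that for $\sigma=L$. We do not quantify the benefit of very small noise.
\item The constants are large, and we make no claim about practical performance.
\end{enumerate}
\end{remark}

\section{The Estimator of Theorem \ref{thm:main}}\label{sec:est}

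\subsection{Notation and preliminaries}

The letters $C,c$ denote positive absolute constants whose values may vary. We write $\|g\|_\Omega^2=\int_\Omega g^2\,d\PP$ and $\|g\|=\|g\|_{B_d}$. After dividing the responses by $L$ and increasing $\sigma$ if necessary, we may assume
\[
L=1\le\sigma,\qquad \nu=n/\sigma^2\le n .
\]
For a compact convex set $D\subset\R^d$, its width function is the seminorm $w_D(u)=\max_{p,q\in D}\ip{p-q}{u}$.

\begin{definition}
An \emph{envelope} $E$ consists of a polytope $D\subset\R^d$ with nonempty interior and a finite nonempty set of \emph{anchors} $(z,y)\in\R^d\times\R$. Let $\cA_E$ be the set of affine functions $a$ with $\nabla a\in D$ and $a(z)\le y$ for every anchor $(z,y)$. For $s\ge0$ put
\[
U_E(x)=\max_{a\in\cA_E}a(x),\qquad D_E(x,s)=\{\nabla a:\ a\in\cA_E,\ a(x)\ge U_E(x)-s\}.
\]
We say that $E$ has \emph{size $T$ on $\Omega$} if $z\in\Omega$ for every anchor $(z,y)$, and $w_D(x-x')\le T$ for all $x,x'\in\Omega$.
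\end{definition}

The set $D_E(x,s)$ is the $s$-subdifferential of $U_E$ at $x$. It is cut out of $D$ by one inequality per anchor $(z,y)$, namely $\ip{p}{z-x}\le y-U_E(x)+s$.

\begin{definition}\label{def:nbhd}
Given $E$ and a scale $t>0$, write $D_z=D_E(z,2t)$ and $|u|_z=w_{D_z}(u)$. A \emph{neighborhood} of $z$ is a Borel set $V_z$ with
\[
\{x:|x-z|_z\le t/20\}\subset V_z\subset\{x:|x-z|_z\le t/10\}.
\]
\end{definition}

The risk analysis is valid for any fixed measurable rule for choosing neighborhoods. The freedom is used only in Appendix \ref{app:linear}.

For each $x$, fix an affine function $a_x\le f^*$ with $a_x(x)=f^*(x)$. Its gradient lies in $B_d$.

\begin{definition}
The envelope $E$ is \emph{$t$-accurate on $S$} if $a_x\in\cA_E$ and $U_E(x)\le f^*(x)+t$ for every $x\in S$. A number $y_z$ is a \emph{correct label} for $z$ at scale $t$ if $0\le y_z-f^*(z)\le t/3$.
\end{definition}

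We use the median of means in the following standard form. Let $R$ be odd, and let $M_1,\dots,M_R$ be independent, with $|\E M_i-\mu|\le\eta$ and $\operatorname{Var}M_i\le s^2$. By the inequalities of Chebyshev and Hoeffding,
\begin{equation}\label{eq:mom}
\Pr\big(|\operatorname{median}(M_1,\dots,M_R)-\mu|>\eta+2s\big)\le e^{-R/8}.
\end{equation}
It yields a rule for selecting from a finite list.

\begin{lemma}\label{lem:select}
Fix a Borel set $\Omega$ and a finite set $\cG$ of functions with $|g-f^*|\le10$ on $\Omega$. Divide $Rb$ observations into an odd number $R$ of blocks of size $b$. Let $Z(g,g')$ be the median of the block averages of
\[
\mathbf 1_\Omega(X)\big[(Y-g(X))^2-(Y-g'(X))^2\big],
\]
and let $\widehat g$ minimize $\max_{g'\in\cG}Z(g,g')$ over $g\in\cG$. With probability at least $1-|\cG|e^{-R/8}$,
\[
\|\widehat g-f^*\|_\Omega^2\le4\min_{g\in\cG}\|g-f^*\|_\Omega^2+C\sigma^2/b .
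\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

Two deterministic lemmas drive the construction. The first bounds the number of cells. It makes no reference to $f^*$, so it remains valid when labels are wrong.

\begin{lemma}[Packing]\label{lem:pack}
There is an absolute constant $A\ge2$ with the following property. Let $E$ have size $T$ on $\Omega$, and let $0<t\le T$. Then $D_z$ has nonempty interior for every $z\in\Omega$. If $z_1,\dots,z_N\in\Omega$ satisfy $|z_j-z_i|_{z_i}>t/20$ for all $i<j$, then
\[
N\le(AT/t)^{d/2}.
\]
\end{lemma}

The second says that one correct label halves the error throughout a neighborhood.

\begin{lemma}[Refinement]\label{lem:refine}
Let $E$ be $t$-accurate on $S$, let $z\in S$, and let $Q\subset S\cap V_z$.
\begin{enumerate}
\item[(a)] We have $U_E(z)-t\le f^*(z)\le U_E(z)$. For all $x\in Q$ and $q\in D_z$,
\[
|f^*(x)-f^*(z)-\ip{q}{x-z}|\le t/10 .
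\]
\item[(b)] Let $y_z$ be a correct label. Then $|y_z+\ip{q}{x-z}-f^*(x)|\le t/2$ for all $x\in Q$ and $q\in D_z$. The envelope with polytope $D_z$ and single anchor $(z,y_z)$ is $t/2$-accurate on $Q$.
\item[(c)] Let $E'$ be obtained by adding to $E$ anchors lying on or above the graph of $f^*$, one of which is $(z,y_z)$ with $y_z$ correct. Then $E'$ is $t/2$-accurate on $Q$.
\end{enumerate}
\end{lemma}

\paragraph{One step.}
The algorithm maintains a predictor $g:B_d\to\R$ and a collection of \emph{nodes} with disjoint regions. A node has a fixed region $\Omega$, an \emph{active set} $S\subset\Omega$, and an envelope $E$. A step at scale $t$, with threshold $m$ and a fresh batch of observations, does the following in a node.
\begin{enumerate}
\item Read the covariates in order, ignoring those outside $S$. A point becomes a \emph{center} if it lies in the neighborhood of no earlier center. The \emph{cell} of a center $z$ is
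\[
Q_z=(S\cap V_z)\setminus\bigcup_{z'\text{ earlier than }z}V_{z'} .
\]
A cell is \emph{heavy} if it contains at least $m$ points of the batch.
\item For each heavy cell, let $q_z$ be the lexicographically smallest point of $D_z$, and obtain a label $y_z$ as specified below. Redefine $g(x)=y_z+\ip{q_z}{x-z}$ on $Q_z$.
\item Finish in one of two ways.
\begin{itemize}
\item \emph{Update:} add the anchors $(z,y_z)$ of all heavy cells to $E$, and replace $S$ by the union of the heavy cells.
\item \emph{Split:} replace the node by one child for each heavy cell. The child's region and active set are $Q_z$, its polytope is $D_z$, and its only anchor is $(z,y_z)$.
\end{itemize}
\end{enumerate}
Points of $S$ outside the heavy cells are \emph{discarded}, and $g$ never changes there again. Splitting keeps the computations in each node small. The next lemma controls what is discarded.

\begin{lemma}\label{lem:lost}
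Fix a node and suppose that no sequence of points creates more than $N$ centers in it. After a step with threshold $m$ and a batch of $n'$ observations, the discarded set has expected $\PP$-measure at most $mN/(n'+1)$.
\end{lemma}

\paragraph{Parameters.}
Let $r\ge1$ be an integer, which will bound the number of splits. Put
\[
A_1=\lceil\log_2(2A^3)\rceil,\qquad J=\Big\lfloor\frac{2\log_2\nu}{d+4}\Big\rfloor-A_1r,\qquad t_j=8\cdot2^{-j}.
\]
If $J<1$, we output the mean of the responses. Its risk is at most $8+2/\nu$. In this case $\nu^{-4/(d+4)}\ge4^{-A_1r-1}$, so the risk is at most $C^r\Psi_n$.

From now on $J\ge1$. Then $\nu\ge2^{A_1r(d+4)/2}$, and by enlarging $A$ we may assume that $\nu$ exceeds any given absolute constant. Set $N_j=(A^{r+1}2^j)^{d/2}$. Since $2^{A_1r}\ge2A^{r+2}$, the definition of $J$ gives
\begin{equation}\label{eq:param}
t_J^2\le C^r\nu^{-\frac4{d+4}},\qquad (2A)^{d/2}N_J\le\nu^{\frac d{d+4}},\qquad \max(2^d,A^{d/2})\le\nu^{1/r}.
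\end{equation}

There are $J$ steps, and step $j\in\{0,\dots,J-1\}$ works at scale $t_j$. Let $k$ be the largest integer in $\{0,\dots,J\}$ such that
\begin{equation}\label{eq:k}
k=0\qquad\text{or}\qquad(A2^k)^{d/2}\le r^{-1}\log\nu .
\end{equation}
Put $J_0=J-k$ and $h=\lceil J/r\rceil$, and let $R$ be the least odd integer with $R\ge40\log\nu$. Labels are estimated in the steps $j<J_0$ and guessed in the last $k$ steps. The thresholds are
\[
m_j=R\,\lceil900\sigma^2/t_j^2\rceil\quad(j<J_0),\qquad m_j=1\quad(j\ge J_0).
\]

The sample is divided into disjoint batches.
\begin{itemize}
\item The initial batch has $\lceil n/4\rceil$ observations. Let $\bar Y$ and $\bar\xi$ be the averages of its responses and of its noise variables.
\item Step $j$ receives $n_j=\lfloor n/(5l(l+1))\rfloor$ observations, where $l=J_0-j$ for $j<J_0$ and $l=J-j$ for $j\ge J_0$.
\item The final batch consists of $R$ blocks of size $b=\lfloor n/(5R)\rfloor\ge n/(10R)$.
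\end{itemize}
These sizes add up to at most $\lceil n/4\rceil+3n/5\le n$.

The initial polytope is
\[
D_0=\{p:\ip{p}{v}\le2\sqrt d\ \text{ for all }v\in\mathbb Z^d\cap2\sqrt d\,B_d\}.
\]
It satisfies $B_d\subset D_0\subset2B_d$. For the second inclusion, round $\frac32\sqrt d\,p/|p|$ to a nearest lattice point $v$; then $|v|\le2\sqrt d$ and $\ip pv\ge\sqrt d\,|p|$. There are at most $\vol(\frac52\sqrt d\,B_d)\le C^d$ inequalities, and they can be listed coordinate by coordinate in time $C^d$.

\begin{algorithm}[H]
\caption{Convex regression by refinement of envelopes}\label{alg}
\begin{algorithmic}[1]
\State Set $g\equiv\bar Y$. Create a root with $\Omega=S=B_d$, polytope $D_0$ and anchor $(0,\bar Y+2)$.
\Statex All labels below are clipped to the interval $I=[\bar Y-3,\bar Y+3]$.
\Statex \textbf{Part I: estimated labels}
\For{$j=0,\dots,J_0-1$}
\State Perform step $j$ in every node. In a heavy cell, divide the first $m_j$ observations into $R$ equal blocks, and let $y_z$ be $t_j/6$ plus the median of the block averages of $Y_i-\ip{q_z}{X_i-z}$.
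\State Finish by splitting if $h$ divides $j+1$ or $j=J_0-1$, and by updating otherwise.
\EndFor
\Statex \textbf{Part II: guessed labels}
\For{every node $v$ that is now present, called a \emph{leaf}, with region $\Omega_v$}
\State Perform steps $J_0,\dots,J-1$, always updating. At each center, branch over the three labels $U_E(z)$, $U_E(z)-t_j/3$ and $U_E(z)-2t_j/3$. All branches use the same batches.
\State Let $\cG_v$ be the list of resulting predictors on $\Omega_v$.
\State Select $\widehat g_v\in\cG_v$ by Lemma \ref{lem:select}, using the final batch.
\EndFor
\State \Return $\widehat f$, equal to $\widehat g_v$ on each $\Omega_v$ and to $g$ elsewhere.
\end{algorithmic}
\end{algorithm}

All polytopes lie in $D_0\subset2B_d$, and all labels lie in $I$. Hence every predictor on every branch satisfies
\begin{equation}\label{eq:bounded}
|g-\bar Y|\le7\quad\text{on }B_d .
\end{equation}

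\paragraph{Counting cells and branches.}
The root has size $8=t_0$ on $B_d$. A child created at scale $t$ has size $t/2$ on its region, because $|x-x'|_z\le t/5$ for $x,x'\in V_z$. Updates change neither the polytope nor the region, and add anchors only inside the region. So a node whose first step is $i$ has size $t_i$ throughout its life. By Lemma \ref{lem:pack}, it creates at most $(A2^{j-i})^{d/2}$ centers at step $j$, whatever the data and the labels.

By induction, if $s$ splitting steps precede step $i$ and the last of them is step $i-1$, then there are at most $(A^s2^i)^{d/2}$ nodes. There are at most $\lceil J_0/h\rceil\le r$ splitting steps. Therefore there are at most $N_{J_0}$ leaves, and the bounds for the individual nodes at step $j$ add up to at most $N_j$.

Along any branch of a leaf, the number of guesses is at most $\sum_{i<k}(A2^i)^{d/2}$. As $\log3/(\sqrt2-1)<3$, the number of branches is at most $\exp(3(A2^k)^{d/2})$, and it is $1$ if $k=0$. By \eqref{eq:k},
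\begin{equation}\label{eq:list}
|\cG_v|\le\nu^{3/r}.
\end{equation}

\paragraph{Correctness of the labels.}
For the analysis, define the \emph{reference run} by following, in every leaf, the branch that takes the first correct label at each guess, or the first label if none is correct. Let $S_j$ be the union of its active sets before step $j$, let $S_J$ be that union at the end, and let $g^\circ$ be its final predictor. The state of this run before step $j$ is independent of the batch for step $j$.

Let $\cH_0=\{|\bar\xi|\le1\}$. Since $\E\bar\xi^2\le4/\nu$, we have $\Pr(\cH_0^c)\le4/\nu$. On $\cH_0$ we have $|\bar Y-f^*(0)|\le2$, so $f^*(B_d)\subset I$ and clipping preserves the correctness of a label. Moreover, for the root and $x\in B_d$, we have $a_x\in\cA_E$ and $U_E(x)\le\bar Y+4\le f^*(x)+7$. Thus on $\cH_0$ the following statement holds for $j=0$:
\begin{equation}\label{eq:inv}
\text{every envelope is $t_j$-accurate on its active set, and $|g-f^*|\le t_j$ on $S_j$.}
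\end{equation}
By Lemma \ref{lem:refine}(b) and (c), it passes from $j$ to $j+1$ if all labels in step $j$ are correct.

Suppose that $\cH_0$ and \eqref{eq:inv} hold before a step $j<J_0$. Condition on the past and on the covariates of the current batch. This determines the cells and the blocks. By Lemma \ref{lem:refine}(a), each block average in $Q_z$ has mean within $t_j/10$ of $f^*(z)$, and its standard deviation is at most $t_j/30$. By \eqref{eq:mom}, the median is within $t_j/10+t_j/15=t_j/6$ of $f^*(z)$, except with probability $\nu^{-5}$. In that case $y_z$ is correct.

Let $\cH_1$ be the event that $\cH_0$ holds and all labels in Part I are correct. Since $\sum_{j<J}N_j\le3N_J\le3\nu$, we get $\Pr(\cH_1^c)\le7/\nu$. In Part II, Lemma \ref{lem:refine}(a) shows that one of the three labels is correct whenever \eqref{eq:inv} holds. So on $\cH_1$ the reference run satisfies \eqref{eq:inv} for all $j\le J$, and
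\begin{equation}\label{eq:ref}
\|g^\circ-f^*\|^2\le t_J^2+\sum_{j<J}t_j^2\,\PP(S_j\setminus S_{j+1}).
\end{equation}

\paragraph{The risk.}
Lemma \ref{lem:lost}, applied conditionally on the past, gives $\E\,\PP(S_j\setminus S_{j+1})\le m_jN_j/(n_j+1)$. We have $t_j^2m_j\le CR\sigma^2$ in Part I and $t_j^2m_j\le64\sigma^2$ in Part II. Since $N_{j-l}=2^{-ld/2}N_j$,
\begin{equation}\label{eq:lostsum}
\E\sum_{j<J}t_j^2\,\PP(S_j\setminus S_{j+1})
\le C\,\frac{RN_{J_0}+N_J}{\nu}\sum_{l\ge1}l(l+1)2^{-ld/2}
\le C\,\frac{RN_{J_0}+N_J}{\nu}.
\end{equation}

Now condition on everything except the final batch. On $\cH_1$, all candidates are within $10$ of $f^*$ by \eqref{eq:bounded}. By \eqref{eq:list} and a union bound, the conclusion of Lemma \ref{lem:select} holds in all leaves except with probability $N_{J_0}\nu^{3}\nu^{-5}\le1/\nu$. Let $\cH_2$ be the event that $\cH_1$ and all these conclusions hold. The restriction of $g^\circ$ to $\Omega_v$ belongs to $\cG_v$, and $\widehat f=g^\circ$ outside the leaves. Summing over the leaves, on $\cH_2$ we obtain
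\begin{equation}\label{eq:sel}
\|\widehat f-f^*\|^2\le4\|g^\circ-f^*\|^2+CRN_{J_0}/\nu .
\end{equation}
We always have $|\widehat f-f^*|\le9+|\bar\xi|$. Hence $\cH_2^c$ contributes at most $162\Pr(\cH_2^c)+2\E\bar\xi^2\le C/\nu$ to the risk.

It remains to bound $RN_{J_0}$, and this is where the logarithm disappears. If $k<J$, the maximality of $k$ gives $\log\nu<r(A2^{k+1})^{d/2}$. By \eqref{eq:param},
\[
RN_{J_0}\le C\,2^{-kd/2}N_J\log\nu\le Cr(2A)^{d/2}N_J\le Cr\,\nu^{\frac d{d+4}} .
\]
If $k=J$, Part I is empty and the root is the only leaf. Then $N_{J_0}$ can be replaced by $1$ in \eqref{eq:lostsum} and \eqref{eq:sel}, and $R\le C\nu^{1/5}\le C\nu^{d/(d+4)}$. In both cases, \eqref{eq:param} and \eqref{eq:ref}--\eqref{eq:sel} give
\begin{equation}\label{eq:risk}
\cR_n(\widehat f,\cF_1,\PP)\le C^r\big(\nu^{-\frac4{d+4}}+\nu^{-1}\big)=C^r\Psi_n .
\end{equation}

\paragraph{The runtime in part (ii).}
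Take $V_z=\{x:|x-z|_z\le t/10\}$. In Part I, a node creates at most $(A2^{h-1})^{d/2}\le\nu^{2/r}$ centers per step, by \eqref{eq:param} and $h-1\le J/r$. The same bound holds in Part II by \eqref{eq:k}. Each polytope $D_z$ is described by the inequalities of $D_0$ and one inequality per anchor of the node and its ancestors. This makes at most $C^d+CJ\nu^{2/r}$ inequalities.

Computing $U_E(z)$, $q_z$ or $|x-z|_z$ requires at most $d+1$ linear programs in at most $d+1$ variables. Such a program with $M$ constraints can be solved in expected time $C^dM$ \cite{SW}. To follow a point through all steps along one branch, we test at most $J\nu^{2/r}$ neighborhoods. There are at most $\nu^{3/r}$ branches in a leaf. Once the candidates have been evaluated, selection in a leaf containing $n_v$ points of the final batch takes $O(|\cG_v|^2(R+n_v))$ operations.

There are at most $n$ leaves. Also $C^d\le\nu^{C'/r}$ for an absolute constant $C'$, and $d,J,R\le C\log\nu\le Cr\nu^{1/r}$. So the expected total time is $O_r(dn^{1+C/r})$, and an evaluation takes expected time $O_r(dn^{C/r})$. Choosing $r=\lceil C/\gamma\rceil$ in \eqref{eq:risk} proves part (ii). \qed

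\subsection{On Lemma \ref{lem:pack}: counting cells by volume}

We attach to each center a subset of $\R^d\times\R^d$, the product of a set of positions and a set of slopes. These products are disjoint and each has volume of order at least $t^d$. They all lie in a set whose volume is of order at most $(Tt)^{d/2}$.

Fix an envelope $E$ and drop it from the notation. For $p\in D$ put
\[
\phi(p)=\max_{(z,y)\text{ anchor}}(\ip pz-y),\qquad G(x,p)=U(x)+\phi(p)-\ip px .
\]
The largest member of $\cA_E$ with gradient $p$ is $\ip p\cdot-\phi(p)$. Hence $G(x,\cdot)$ is convex on $D$ with minimum $0$, and $D(x,s)=\{p\in D:G(x,p)\le s\}$. For $p,q\in D$,
\begin{equation}\label{eq:four}
G(x,p)+G(z,q)-G(z,p)-G(x,q)=-\ip{p-q}{x-z}.
\end{equation}

\begin{lemma}\label{lem:stable}
If $w_{D(z,s)}(x-z)\le\rho<s$, then $D(x,s-\rho)\subset D(z,s)\subset D(x,s+\rho)$.
\end{lemma}

\begin{proof}
Choose $q$ with $G(z,q)=0$. Suppose that $p\in D$ and $\lambda=G(z,p)>s$. By convexity, $q+(s/\lambda)(p-q)\in D(z,s)$, so $|\ip{p-q}{x-z}|\le\rho\lambda/s$. Then \eqref{eq:four} gives $G(x,p)\ge\lambda(1-\rho/s)>s-\rho$. This proves the first inclusion.

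Next choose $q$ with $G(x,q)=0$. By the first inclusion, $q\in D(z,s)$. For $p\in D(z,s)$, \eqref{eq:four} gives $G(x,p)\le G(z,p)-\ip{p-q}{x-z}\le s+\rho$.
\end{proof}

We need two classical results. Let $K^\circ$ denote the polar of $K$, and let $\omega_d=\vol(B_d)$.
\begin{itemize}
\item \emph{Milman's theorem} \cite{Mil}, \cite[Chapter 8]{AGM}. There is an absolute constant $C_0\ge1$ such that every origin-symmetric convex body $K\subset\R^d$ has an origin-symmetric ellipsoid $\cE$ with the following property. Each of $K,\cE$ is covered by at most $C_0^d$ translates of the other, and the same holds for $K^\circ,\cE^\circ$. In particular $\vol(K)\vol(K^\circ)\ge C_0^{-2d}\omega_d^2$, which is the Bourgain--Milman inequality.
\item \emph{The Rogers--Shephard inequality} \cite{RS}. Every convex body $D$ satisfies $\vol(D-D)\le\binom{2d}d\vol(D)\le4^d\vol(D)$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem:pack}]
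Let $z\in\Omega$ and choose $q$ with $G(z,q)=0$. For $p\in D$,
\[
G(z,p)=G(z,p)-G(z,q)\le\max_{(z',y')\text{ anchor}}\ip{p-q}{z'-z}\le T .
\]
By convexity, $q+(t/T)(D-q)\subset D_z$. So $D_z$ has nonempty interior, and
\begin{equation}\label{eq:normcomp}
|u|_z\ge(t/T)\,w_D(u).
\end{equation}

Put $\rho=t/60$ and $M_i=\{u:|u|_{z_i}\le\rho\}=\rho(D_{z_i}-D_{z_i})^\circ$. We claim that the sets $z_i+M_i$ are disjoint. Suppose that $x$ lies in those with indices $i<j$. Lemma \ref{lem:stable} gives $D_{z_i}\subset D(x,2t+\rho)$ and $D(x,2t-\rho)\subset D_{z_j}$. Shrinking $D(x,2t+\rho)$ by the factor $1/2$ about a zero of $G(x,\cdot)$ gives a subset of $D(x,2t-\rho)$. Therefore $|\cdot|_{z_i}\le2|\cdot|_{z_j}$, and
\[
|z_j-z_i|_{z_i}\le|x-z_i|_{z_i}+2|x-z_j|_{z_j}\le3\rho=t/20 ,
\]
contrary to the hypothesis.

The products $(z_i+M_i)\times D_{z_i}$ are thus disjoint. By the two cited results, each has volume at least $(\rho/(4C_0^2))^d\omega_d^2$. Let $K=D-D$. By Lemma \ref{lem:stable} and \eqref{eq:normcomp}, all the products lie in
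\[
\Sigma=\{(x,p)\in(z_1+2TK^\circ)\times D:\ G(x,p)\le3t\}.
\]

To bound the volume of $\Sigma$, let $\cE$ be Milman's ellipsoid for $K$. Since $D$ lies in a translate of $K$, the set $\Sigma$ is covered by $C_0^{2d}$ translates of $2T\cE^\circ\times\cE$. A linear change of variables $(x,p)\mapsto(\Lambda x,\Lambda^{-\top}p)$ preserves volume and the pairing $\ip px$. We choose it so that both factors become $\sqrt{2T}B_d$.

By \eqref{eq:four}, any two points of $\Sigma$ satisfy $\ip{p-p'}{x-x'}\ge-6t$. Following Minty \cite{Min}, pass to the coordinates $(x,x+p)$, which again preserves volume. If $x+p=x'+p'$, the last inequality reads $|x-x'|^2\le6t$. Within one translate, $x+p$ ranges over a ball of radius $2\sqrt{2T}$. For each value of $x+p$, the point $x$ ranges over a set of diameter at most $\sqrt{6t}$. Fubini's theorem gives
\[
\vol(\Sigma)\le C_0^{2d}(48\,Tt)^{d/2}\omega_d^2 .
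\]
Dividing by the lower bound for one product proves the lemma with $A=48\cdot240^2C_0^8$.
\end{proof}

\appendix

\section{Proofs of the Remaining Lemmas}\label{app:lemmas}

\subsection{Proof of Lemma \ref{lem:refine}}

Suppose that $x\in S\cap V_z$, $a\in\cA_E$ and $a(x)\ge f^*(x)$. Then $a(x)\ge U_E(x)-t$. By Lemma \ref{lem:stable} with $s=2t$ and $\rho=t/10$,
\begin{equation}\label{eq:slope}
\nabla a\in D_E(x,t)\subset D_z .
\end{equation}
In particular, $\nabla a_z\in D_z$, and $\nabla a_x\in D_z$ for all $x\in Q$.

(a) The first assertion follows from $t$-accuracy at $z$. For the second, convexity gives
\[
\ip{\nabla a_z}{x-z}\le f^*(x)-f^*(z)\le\ip{\nabla a_x}{x-z}.
\]
Both outer terms are within $|x-z|_z\le t/10$ of $\ip q{x-z}$.

(b) The first assertion follows from (a), since $t/3+t/10\le t/2$. The function associated with the new envelope is $y_z+\max_{q\in D_z}\ip q{x-z}$, which is therefore at most $f^*(x)+t/2$ on $Q$. For $x\in Q$, the function $a_x$ is admissible for this envelope, because $\nabla a_x\in D_z$ and $a_x(z)\le f^*(z)\le y_z$.

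(c) Let $x\in Q$. Since $a_x\le f^*$, we have $a_x\in\cA_{E'}$. Let $a\in\cA_{E'}\subset\cA_E$ attain $U_{E'}(x)$. Then $a(x)\ge a_x(x)=f^*(x)$, so $\nabla a\in D_z$ by \eqref{eq:slope}. By (b),
\[
U_{E'}(x)=a(x)\le y_z+\ip{\nabla a}{x-z}\le f^*(x)+t/2 . \qed
\]

\subsection{Proof of Lemma \ref{lem:lost}}

Extend the batch $X_1,\dots,X_{n'}$ by one more independent point. A cell does not change after its center has been read, and it contains no point read before its center. Let $F_i$ be the union of the cells containing at least $m$ of the first $i$ points. The sets $F_i$ increase, and the discarded set is $S\setminus F_{n'}$.

If $X_i\in S\setminus F_{i-1}$, then $X_i$ is among the first $m$ points of its cell. This happens for at most $mN$ indices. Since $X_i$ is independent of $F_{i-1}$,
\[
(n'+1)\,\E\,\PP(S\setminus F_{n'})\le\sum_{i=1}^{n'+1}\E\,\PP(S\setminus F_{i-1})
=\E\sum_{i=1}^{n'+1}\mathbf 1\{X_i\in S\setminus F_{i-1}\}\le mN . \qed
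\]

\subsection{Proof of Lemma \ref{lem:select}}

Write $\Delta_g=\|g-f^*\|_\Omega$, and let $g_*$ minimize it over $\cG$, with value $\Delta_*$. The variable that is averaged in $Z(g,g_*)$ equals
\[
\mathbf 1_\Omega(X)\,(g-g_*)(X)\,\big[(g+g_*-2f^*)(X)-2\xi\big].
\]
Its mean is $\Delta_g^2-\Delta_*^2$. Its second moment is at most $(400+4\sigma^2)\|g-g_*\|_\Omega^2\le C\sigma^2\Delta_g^2$, since $\sigma\ge1$. By \eqref{eq:mom} and a union bound, with the stated probability every $g\in\cG$ satisfies
\[
Z(g,g_*)\ge\Delta_g^2-\Delta_*^2-C\sigma\Delta_g/\sqrt b\ \ge\ \tfrac12\Delta_g^2-\Delta_*^2-\beta,
\qquad\beta=\frac{C^2\sigma^2}{2b}.
\]
As $R$ is odd, $Z$ is antisymmetric. Hence $\max_gZ(g_*,g)\le\Delta_*^2+\beta$, and
\[
\tfrac12\Delta_{\widehat g}^2-\Delta_*^2-\beta\le Z(\widehat g,g_*)\le\max_gZ(\widehat g,g)\le\max_gZ(g_*,g)\le\Delta_*^2+\beta . \qed
\]

\section{The Linear-Time Implementation}\label{app:linear}

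We prove Theorem \ref{thm:main}(i). The dimension is now fixed, and $r$ will depend only on $d$. We choose neighborhoods that are unions of grid boxes, so that observations can be handled by table lookups.

\paragraph{The grid of a node.}
Consider a node with region $\Omega$, polytope $D$, first anchor at $z_0$, and first scale $T$. Among the differences of vertices of $D$, find $v_1,\dots,v_d$ whose determinant has the largest absolute value. By multilinearity, this is also the maximum over all $d$-tuples in $D-D$. By Cramer's rule, every point of $D-D$ is a combination of the $v_i$ with coefficients in $[-1,1]$. Hence
\begin{equation}\label{eq:auer}
\max_i|\ip{v_i}u|\le w_D(u)\le d\max_i|\ip{v_i}u| .
\end{equation}
Put $H=\max(h,k)$ and $\eta=2^{-H}T/(40d)$. Define $\pi(x)$ by
\[
\ip{v_i}{\pi(x)-z_0}=\eta\big\lfloor\ip{v_i}{x-z_0}/\eta\big\rfloor,\qquad i=1,\dots,d,
\]
and call the level sets of $\pi$ \emph{boxes}. By \eqref{eq:auer}, the region $\Omega$ lies in an explicit array of at most $(2T/\eta+2)^d=O_d(2^{Hd})=O_d(\nu^{2/r})$ boxes.

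Every scale used in the node satisfies $t\ge2^{-H}T$. Since $D_z\subset D$, we have $|x-\pi(x)|_z\le d\eta\le t/40$. Therefore
\[
V_z=\{x:\ |\pi(x)-z|_z\le3t/40\}
\]
is a neighborhood in the sense of Definition \ref{def:nbhd}, and the risk bound \eqref{eq:risk} applies. With this choice, every cell and active set of the node is the intersection of $\Omega$ with a union of boxes. Every predictor formed in the node is affine on the intersection of $\Omega$ with each box.

\paragraph{Work per observation.}
Each node keeps a table recording, for every box, whether it is active, its current cell or child, and the affine formula for the predictor. Each observation belongs to at most one batch. It reaches the current node, or is found to be discarded, after at most $r+1$ lookups.

In Part I, the observation is then appended to the list of its cell. If it is a new center, we first update the table by a pass through the boxes, and charge that pass to the node. Block averages cost $O_d(1)$ per observation.

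In the steps of Part II, the responses are not used and $m_j=1$. Once one point of a box has been read, that box is either inactive or covered by a neighborhood. So later points in the box cannot become centers, on any branch. It suffices to retain the first point of each box in each batch.

For the final batch, we accumulate the sums of $1,X,XX^\top,Y,XY$ for each pair of a leaf's box and a block. The candidates are affine on boxes, so these sums determine all the block averages of
\[
(Y-g)^2-(Y-g')^2=g^2-g'^2-2Y(g-g').
\]
Altogether, the work charged to observations is $O_{d,r}(n)$.

\paragraph{Work per node.}
The remaining tasks are to find the $v_i$, solve the linear programs, update the tables, compute medians, enumerate the branches and compare the candidates. The numbers of boxes, inequalities, steps, blocks and branches of a node are all $O_d(\nu^{3/r}\log\nu)$. In fixed dimension, each task takes time polynomial in these numbers, even if all vertices are enumerated by brute force. So the work per node is $O_{d,r}((\nu^{1/r}\log\nu)^{\kappa})$, with an exponent $\kappa=\kappa(d)$ that does not depend on $r$.

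By \eqref{eq:param}, there are at most $(r+1)\nu^{d/(d+4)}$ nodes. Choose $r>\kappa(d+4)/4$. The total work charged to nodes is then $O_d(\nu)\le O_d(n)$. Evaluating $\widehat f(x)$ takes at most $r+1$ lookups and one affine evaluation. \qed

\section{From a Piecewise Affine to a Convex Estimator}\label{app:proper}

We prove Theorem \ref{thm:main}(iii). Halving the sample changes $\Psi_n$ by a constant factor, and for a single observation we may output $Y_1$. So assume that we have $n$ observations and $n$ further covariates $X_1',\dots,X_n'$. Let $\|\cdot\|_n$ be the empirical $L_2$ norm of the latter. Compute $\widehat f$ from the first sample with $r=1$. If $J<1$, it is constant and we are done. Otherwise let
\[
\cG=\{g\in\cF_1:\ |g(0)-\bar Y|\le2\}.
\]

\paragraph{The projection.}
Put $X_0'=0$. Minimize $n^{-1}\sum_{i=1}^n(y_i-\widehat f(X_i'))^2$ over $(y_i,p_i)_{i=0}^n$, subject to
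\[
|y_0-\bar Y|\le2,\qquad|p_i|\le1,\qquad y_i+\ip{p_i}{X_j'-X_i'}\le y_j+1/n\quad(0\le i,j\le n).
\]
The feasible set is convex. It contains the ball of radius $c/n$ centered at $y_i\equiv\bar Y$, $p_i\equiv0$, and lies in the concentric ball of radius $C\sqrt n$. The ellipsoid method \cite{GLS} therefore finds a feasible point within $1/n$ of the optimal value in time polynomial in $dn$.

The function $\max_i(y_i+\ip{p_i}{x-X_i'})$ takes a value in $[y_j,y_j+1/n]$ at $X_j'$. Lowering it by at most $1/n$ gives a function $\widetilde f\in\cG$, which is our estimator. On $\cH_0$, the values and subgradients of $f^*$ are feasible, so
\begin{equation}\label{eq:proj}
\|\widetilde f-f^*\|_n\le2\|\widehat f-f^*\|_n+2n^{-1/2}.
\end{equation}

\paragraph{A net for $\cG$.}
We need Bronshtein's entropy bound \cite{Bro} with a dimension-free constant, and our lemmas provide it. Starting at the root, perform $J$ steps with guessed labels and no splits. Instead of taking the centers from a sample, choose them by a fixed rule until their neighborhoods cover $B_d$, and treat every cell as heavy. Lemma \ref{lem:pack} shows that each step terminates.

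As in \eqref{eq:list}, the resulting list $\cN$ of predictors satisfies
\[
\log|\cN|\le3(A2^J)^{d/2}\le3\nu^{d/(d+4)}.
\]
Nothing is discarded. The argument for \eqref{eq:inv}, with any $g\in\cG$ in place of $f^*$, shows that $g$ is within $t_J$ of a member of $\cN$, uniformly on $B_d$.

\paragraph{The risk.}
Condition on the first sample and assume $\cH_0$. For $g\in\cN$, the variable $W=(g-f^*)^2(X')$ lies in $[0,100]$ by \eqref{eq:bounded}. Hence $\E e^{-W/100}\le e^{-\E W/200}$. By independence and Jensen's inequality,
\[
\E\max_{g\in\cN}\Big(\tfrac12\|g-f^*\|^2-\|g-f^*\|_n^2\Big)\le\frac{100\log|\cN|}n\le C\nu^{-\frac4{d+4}} .
\]
Approximate $\widetilde f$ by a member of $\cN$, and use \eqref{eq:proj} and $\E\|\widehat f-f^*\|_n^2=\|\widehat f-f^*\|^2$. This bounds the conditional risk of $\widetilde f$ by
\[
C\big(\|\widehat f-f^*\|^2+t_J^2+\nu^{-4/(d+4)}\big).
\]
Outside $\cH_0$ we have $|\widetilde f-f^*|\le5+|\bar\xi|$, which contributes at most $C/\nu$. Now apply \eqref{eq:param} and \eqref{eq:risk} with $r=1$. \qed

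\section{Proof of Theorem \ref{thm:poly}}\label{app:poly}

We use a dyadic decomposition toward the facets, as is customary in entropy bounds for convex functions; compare \cite{GW}. Write $P=\{x:\ell_i(x)\ge0,\ i\le m\}$, where the $\ell_i$ are nonconstant affine functions with $\max_P\ell_i=1$. Shrinking $P$ by the factor $1-s$ about a maximizer of $\ell_i$ gives a subset of $\{\ell_i\ge s\}$. Hence, for $0<s\le1$,
\begin{equation}\label{eq:slab}
\PP(\ell_i\le s)\le\theta\big(1-(1-s)^d\big)\le\theta ds .
\end{equation}

For $\alpha\in\mathbb Z_{\ge0}^m$, define a convex piece and a Euclidean norm by
\[
Q_\alpha=\{x:2^{-\alpha_i-1}<\ell_i(x)\le2^{-\alpha_i}\text{ for all }i\},\qquad
|u|_\alpha^2=\sum_i4^{\alpha_i}\ip{\nabla\ell_i}u^2 .
\]
The pieces partition the interior of $P$, and $Q_\alpha$ has diameter at most $\sqrt m/2$ in its own norm. If $x\in Q_\alpha$ and $|u|_\alpha\le1/2$, then $x+u\in P$. So every subgradient $p$ of $f^*$ at $x$ satisfies $\ip pu\le2\Gamma$ for such $u$. Thus $f^*$ is $4\Gamma$-Lipschitz on $Q_\alpha$ with respect to $|\cdot|_\alpha$. An affine change of variables, computable in time $O_P(1)$, places $Q_\alpha$ in $B_d$ and makes $f^*$ a $2\sqrt m\,\Gamma$-Lipschitz function on it.

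On each piece with $\max_i\alpha_i\le\log_2n$, apply Theorem \ref{thm:main}(i) to the $n_\alpha$ observations in that piece. Predict $0$ on pieces without observations and on the rest of $P$. By \eqref{eq:slab}, the rest of $P$ has mass at most $m\theta d/n$, so it contributes at most $\Gamma^2m\theta d/n$ to the risk.

Let $\beta=4/(d+4)$. Given $n_\alpha$, the observations in $Q_\alpha$ are independent, with covariate distribution $\PP(\cdot\mid Q_\alpha)$. The piece therefore contributes at most $C(P)(\Gamma+\sigma)^2\,\PP(Q_\alpha)\,\E(n_\alpha+1)^{-\beta}$. As $n_\alpha$ is binomial, Jensen's inequality gives
\[
\E(n_\alpha+1)^{-\beta}\le\big(\E(n_\alpha+1)^{-1}\big)^\beta\le(n\PP(Q_\alpha))^{-\beta}.
\]
Finally, \eqref{eq:slab} and $\theta\ge1$ yield
\[
\sum_\alpha\PP(Q_\alpha)^{1-\beta}\le\sum_{s\ge0}(s+1)^m(\theta d2^{-s})^{1-\beta}\le C(P)\,\theta ,
\]
which proves the risk bound.

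At most $(1+\log_2n)^m=O_P(n)$ pieces are used. For a point in one of them, $\alpha_i$ is read from $\lfloor1/\ell_i(x)\rfloor$ in a table of size $2n$. So the total runtime is $O_P(n)$. \qed

\section{Proof of Proposition \ref{prop:lower}}\label{app:lower}

Take $L=1$. If $\nu<1$, then $\Psi_n\le2/\nu$, and the constant functions alone have minimax risk $\sigma^2/n=1/\nu$.

If $\nu\ge1$, put $\delta=\nu^{-1/(d+4)}$, so that $\Psi_n\le2\delta^4$. Let $z_1,\dots,z_N$ be a maximal $\delta$-separated subset of $B_d$. Comparing volumes gives $N\ge\delta^{-d}$. Let $\PP$ be uniform on these points. For $\tau\in\{0,1\}^N$, define $f_\tau\in\cF_1$ by
\[
f_\tau(x)=\max_i\big(\ip{z_i}x-\tfrac12|z_i|^2+\tfrac12\tau_i\delta^2\big).
\]
The separation implies $f_\tau(z_i)=\frac12|z_i|^2+\frac12\tau_i\delta^2$. If $\tau$ and $\tau'$ differ in one coordinate, the Kullback--Leibler divergence between the two laws of the sample is
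\[
\frac{n\delta^4}{8N\sigma^2}\le\frac{\nu\delta^{d+4}}8=\frac18 .
\]
By Pinsker's inequality, their total variation distance is at most $1/4$. Assouad's lemma \cite[Theorem 2.12]{Tsy} then shows that every estimator of $\tau$ gets at least $3N/8$ coordinates wrong in expectation, for some $\tau$.

Given an estimator of the function, estimate $\tau_i$ by rounding its value at $z_i$ to the nearer of the two possibilities. Each wrong coordinate adds at least $(\delta^2/4)^2/N$ to the loss. The risk is therefore at least $3\delta^4/128\ge3\Psi_n/256$. \qed

\end{document}
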